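\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frsl}{\mathfrak{sl}}
\newcommand{\frso}{\mathfrak{so}}
\newcommand{\frsp}{\mathfrak{sp}}
\newcommand{\aut}{\mathfrak{aut}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

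\title{The N\'eron--Severi Lie algebra of a Frobenius module}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a conjecture of Looijenga and Lunts: for a Poincar\'e duality algebra which is generated by its divisor classes and satisfies Hard Lefschetz, every simple factor of the N\'eron--Severi Lie algebra is either a full orthogonal or symplectic algebra or is attached to a Jordan algebra. Up to a short list of small cases, a similar alternative holds for the submodule generated by the unit in the cohomology of any compact K\"ahler manifold, and for the monodromy group of any complete family of Calabi--Yau manifolds. We also construct a smooth projective fivefold whose N\'eron--Severi Lie algebra has a factor of type $G_2$.
\end{abstract}

\section*{Introduction}

Every K\"ahler class on a compact K\"ahler manifold $X$ of dimension $n$ belongs to an $\frsl_2$-triple acting on the cohomology $H(X)$. Looijenga and Lunts \cite{LL} proved that these triples generate a semisimple Lie algebra. When $X$ is projective and only ample classes are used, one obtains the N\'eron--Severi Lie algebra $\frg_{NS}(X)$. It lies in the algebra $\aut(H(X),\phi)$ of endomorphisms preserving the intersection form, and a basic problem is to say when it is smaller.

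Two kinds of behaviour have been observed. For complex tori and hyperk\"ahler manifolds the Lie algebra is the one attached to a Jordan algebra \cite{LL,Ve}. For the flag variety of a simple group \cite{LL}, and for the intersection cohomology of most Schubert varieties \cite{P}, it is all of $\aut$. Both maximality proofs depend on the $\bbP^1$-fibrations carried by these varieties.

Looijenga and Lunts suspected that there is no third possibility for \emph{Frobenius} modules, that is, for Poincar\'e duality algebras generated by the classes that define the Lefschetz operators. They showed that a counterexample would have to be a representation of an exceptional Lie algebra \cite[Introduction and (6.8)]{LL}. Our main result, Theorem \ref{main}, proves their conjecture:

\begin{quote}
\emph{A Frobenius module $A$ is a tensor product of Frobenius modules with simple Lie algebras. Each factor $A_j$ either comes from a Jordan algebra or has Lie algebra $\aut(A_j,\phi)$.}
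\end{quote}

No positivity or geometry is assumed. The theorem applies to smooth projective toric varieties, Chow rings of matroids and coinvariant algebras of finite Coxeter groups. It reduces maximality to a property of one polynomial, the volume form $a\mapsto\int a^n$ (Corollary \ref{volumecor}).

For a general $X$ the subalgebra generated by divisors need not satisfy Hard Lefschetz \cite{HW}, and its natural replacement is the submodule generated by $1$ under the Lie algebra. We determine the structure of this submodule in \S3, up to finitely many exceptional Lie algebras. For instance, if $b_2(X)\geq 6$ and the volume form on $H^2(X)$ is irreducible and is not a Jordan norm, then the Lie algebra defined by $H^2(X)$ acts on it as the full orthogonal or symplectic algebra (Corollary \ref{kahler}).

The argument behind this, given in \S2, needs only commuting operators and no Lefschetz element. In \S5 we apply it to the derivative of a period map. We find that, in a complete family of Calabi--Yau manifolds of any dimension, each simple factor of the monodromy group that moves the holomorphic volume form is Hermitian, or is classical, or accounts for at most five moduli (Theorem \ref{monodromy}). The Hermitian variations were described in \cite{Gr,SZ,FL}. Zariski density was known for particular families, e.g.\ \cite{Be,SXZ}, and an alternative of this kind in weight three is discussed in \cite{Ce}.

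Finally, in \S6 we show that such restrictions fail in the rest of the cohomology: there is a smooth projective fivefold $X$ for which $\frg_{NS}(X)$ has a simple factor $G_2$. We know of no earlier example with an exceptional factor.

The idea of reading constraints off the weighted Dynkin diagram is due to \cite[\S6]{LL}, and for Lefschetz modules our first reductions overlap with theirs. We give complete proofs and do not use \cite[(6.8)]{LL}. The use of Kostant's theorem to control horizontal subspaces is familiar from the rigidity theory of Schubert varieties, see \cite{Ro}. We do not classify all Lefschetz modules, and outside the Frobenius case we do not decide which of the small exceptional cases occur geometrically.

\subsection*{Notation}

Vector spaces, Lie algebras and cohomology groups are taken over $\bbC$. Statements about a real or rational form are statements about its complexification. Simple roots are numbered as in \cite{Bo}, and $\varpi_\alpha$ is the fundamental weight of the simple root $\alpha$. For a dominant weight $\lambda$ we write $V(\lambda)$ for the irreducible module of \emph{lowest} weight $-\lambda$. A \emph{standard} representation of $\frsl_N$, $\frso_N$ or $\frsp_N$ is the defining one, possibly twisted by an automorphism.

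\section{Lefschetz modules}

We recall the basic notions from \cite[\S1]{LL} and \cite[\S1]{P}.

Let $M=\bigoplus_k M_{[k]}$ be a finite dimensional graded vector space, let $h$ act on $M_{[k]}$ by $k$, and let $\fra\subseteq\End(M)$ be a space of commuting operators of degree $2$. An element $e\in\fra$ is \emph{Lefschetz} if $e^k:M_{[-k]}\to M_{[k]}$ is bijective for all $k\geq0$. It then belongs to a unique $\frsl_2$-triple $\{e,h,f_e\}$. Assume that Lefschetz elements exist, and let $\frg=\frg(\fra,M)$ be the Lie algebra generated by $\fra$ and all the $f_e$. We call $M$ a \emph{Lefschetz module} if $\frg$ is semisimple, and $\frg$ its \emph{N\'eron--Severi Lie algebra}.

\begin{lemma}\label{basic}
Let $M$ be a Lefschetz module.
\begin{enumerate}[i)]
\item A tensor on $M$ killed by $h$ and $\fra$ is killed by $\frg$.
\item A graded $\fra$-stable subspace $N$ with $\dim N_{[-k]}=\dim N_{[k]}$ for all $k$ is $\frg$-stable.
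\item If $M$ is irreducible and $\frg^{(1)},\dots,\frg^{(m)}$ are the simple factors of $\frg$, then $M=M_1\otimes\dots\otimes M_m$. Here $M_j$ is an irreducible Lefschetz module for the image of $\fra$ in $\frg^{(j)}$, and its Lie algebra is $\frg^{(j)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A highest weight vector of weight $0$ for $\frsl_2$ is invariant, which gives i). In ii), a Lefschetz element of $M$ is Lefschetz on $N$, so the primitive decomposition of $N$ is part of that of $M$ and $N$ is stable under $f_e$. Part iii) is \cite[(1.2)]{LL}.
\end{proof}

If $M$ is irreducible, all its degrees have the same parity. We then renumber them as $M=M^0\oplus\dots\oplus M^n$, with $M^i=M_{[2i-n]}$, and we write $\frg=\bigoplus\frg_i$ with $\frg_iM^j\subseteq M^{i+j}$. Thus $\fra\subseteq\frg_1$. A Lefschetz element $e$ is Lefschetz on every finite dimensional $\frg$-module. In particular
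\begin{equation}\label{open}
[\frg_0,e]=\frg_1 .
\end{equation}

\subsection{Frobenius modules}

\begin{definition}
Let $M$ be an irreducible Lefschetz module such that $M^0=\bbC v$ is a line. We call $M$ \emph{quasi-Frobenius} if $M^1=\fra v$, and \emph{Frobenius} if $M=\Sym(\fra)v$.
\end{definition}

Both properties pass to the factors $M_j$ in Lemma \ref{basic}. A graded algebra $A$ is \emph{standard} if $A^0=\bbC$ and $A$ is generated by $A^1$. It is Artinian Gorenstein of socle degree $n$ if $A^n$ is a line, $A^{>n}=0$, and the pairing $\int xy$ given by a linear form $\int$ on $A^n$ is perfect. In this case we put $\phi(x,y)=(-1)^i\int xy$ for $x\in A^i$. This form is $(-1)^n$-symmetric.

\begin{lemma}\label{gor}
The Frobenius modules are the standard Artinian Gorenstein algebras $A$ for which $\fra=A^1$ contains a Lefschetz element. For such an algebra $\frg\subseteq\aut(A,\phi)$.
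\end{lemma}
\begin{proof}
Let $A$ be such an algebra. A non-zero $\frg$-submodule is an ideal, so it contains $A^n$, and hence $f_e^nA^n=A^0$. So $A$ is irreducible and $\frg$ is reductive. As $\frg$ is generated by $\frsl_2$-triples, it is semisimple.

Conversely, a Frobenius module is a graded quotient $A$ of $\Sym(\fra)$ with $\dim A^n=1$. The form $\phi$ is $\frg$-invariant by Lemma \ref{basic} i). It is non-zero, hence non-degenerate by irreducibility.
\end{proof}

\subsection{Jordan modules}\label{jordan}

A graded simple Lie algebra is \emph{Hermitian} if $\frg=\frg_{-1}\oplus\frg_0\oplus\frg_1$ with $\frg_1\neq0$. If in this case $\frg_0$ has a non-constant semi-invariant polynomial on $\frg_1$, then $\frg_1$ is a simple Jordan algebra. The semi-invariants are then the scalar multiples of the powers of its norm, which is an irreducible polynomial \cite{MRS}. Up to scalars and changes of coordinates, the \emph{Jordan norms} and their Lie algebras are the following:
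\begin{center}
\begin{tabular}{l|l}
norm & $\frg$\\ \hline
determinant of symmetric $m\times m$ matrices & $\frsp_{2m}$\\
determinant of $m\times m$ matrices & $\frsl_{2m}$\\
Pfaffian of skew $2m\times 2m$ matrices & $\frso_{4m}$\\
non-degenerate quadratic form in $r\geq3$ variables & $\frso_{r+2}$\\
cubic norm of the exceptional Jordan algebra & $E_7$
\end{tabular}
\end{center}
A \emph{Jordan module} is a quasi-Frobenius module with $\frg$ simple Hermitian and $\fra=\frg_1$. These modules are Frobenius, and they are described in \cite[\S2]{LL}.

\section{Abelian subspaces of graded Lie algebras}

In this section $\frg=\bigoplus\frg_i$ is any $\mathbb{Z}$-graded simple Lie algebra. Choose a Cartan subalgebra in $\frg_0$ and a set $\Delta$ of simple roots of non-negative degree, and let $\Delta_i$ be the set of those of degree $i$. We have
$$\frg_1=\bigoplus_{\beta\in\Delta_1}\frg_1^\beta ,$$
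where $\frg_1^\beta$ is spanned by the root spaces of the roots of degree $1$ in which $\beta$ occurs. Each $\frg_1^\beta$ is an irreducible $\frg_0$-module. We write $a_\beta$ for the component of $a\in\frg_1$ in $\frg_1^\beta$.

Every weight of $V(\lambda)$ has the form $-\lambda+\nu$ with $\nu\in\bbN\Delta$. We say that it \emph{involves} the simple roots occurring in $\nu$, and we grade $V(\lambda)$ by $\deg\nu$. If $\lambda\neq0$, the highest weight involves all simple roots. The space $V(\lambda)^0$ is a line $\bbC v$ exactly when the support $\Sigma$ of $\lambda$ does not meet $\Delta_0$. In that case the map $x\mapsto xv$ kills $\frg_1^\beta$ for $\beta\notin\Sigma$ and gives an isomorphism
\begin{equation}\label{deg1}
\bigoplus_{\alpha\in\Sigma\cap\Delta_1}\frg_1^\alpha\;\cong\;V(\lambda)^1 .
\end{equation}

\begin{prop}\label{chain}
Assume that $\Delta=\Delta_0\sqcup\Delta_1$. Let $\fra\subseteq\frg_1$ be an abelian subspace whose projection to every $\frg_1^\beta$ is non-zero, and whose projection to $\frg_1^\alpha$ is surjective for some $\alpha\in\Delta_1$. Put $r=\dim\frg_1^\alpha$, and let $C$ be the connected component of $\alpha$ in $\Delta_0\cup\{\alpha\}$. Then one of the following holds:
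\begin{enumerate}[i)]
\item $C=\Delta$, the algebra $\frg$ is Hermitian and $\fra=\frg_1$;
\item $C\neq\Delta$ is a chain $\alpha=\gamma_1,\gamma_2,\dots,\gamma_r$ of type $A_r$, and no simple root outside $C$ is joined to any of $\gamma_1,\dots,\gamma_{r-1}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\frl$ be the simple subalgebra with Dynkin diagram $C$, so that $\frl_1=\frg_1^\alpha$. We decompose the equation $[a,b]=0$, for $a,b\in\fra$, according to the coefficients of the roots in $\Delta_1$. This gives
\begin{equation}\label{comm}
[a_\alpha,b_\alpha]=0,\qquad [a_\alpha,b_\beta]=[b_\alpha,a_\beta]\quad\text{for }\beta\in\Delta_1\setminus\{\alpha\}.
\end{equation}
By the first equation $\frl_1$ is abelian. So $\frl$ is Hermitian and $\alpha$ has coefficient $1$ in the highest root $\theta$ of $C$. If $C=\Delta$ we are in case i).

Otherwise let $\beta\notin C$ be any simple root joined to $C$. It lies in $\Delta_1$. The root spaces of the roots in $\beta+\bbN(\Delta_0\cup\{\alpha\})$ span an irreducible module, of lowest weight $\beta$, for the Levi subalgebra of $\Delta_0\cup\{\alpha\}$. As an $\frl$-module this is a sum of copies of a non-trivial irreducible module $U$, and $\frg_1^\beta$ is the sum of their lowest graded pieces. The vectors of $U$ killed by $\frl_1$ form its highest graded piece, which differs from the lowest one. So by \eqref{comm}, $a_\alpha=0$ implies $a_\beta=0$.

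Hence $a_\beta=\sigma(a_\alpha)$ for a non-zero linear map $\sigma:\frl_1\to\frg_1^\beta$, and \eqref{comm} says that $\sigma$ is a $1$-cocycle of $\frl_1$. Projecting to a suitable copy of $U$, we obtain a non-zero cocycle with values in the lowest graded piece of $U$. For degree reasons it is not a coboundary.

Let $\mu\neq 0$ be the highest weight of $U$. By Kostant's theorem \cite[Theorem 5.14]{Ko}, $H^1(\frl_1,U)$ is the irreducible $\frl_0$-module of highest weight $s_\alpha(\mu+\rho)-\rho=s_\alpha\mu-\alpha$. Comparing degrees, we see that $s_\alpha\mu$ is a weight of the lowest graded piece of $U$. Therefore $\langle s_\alpha\mu,\gamma^\vee\rangle\leq0$ for each positive root $\gamma$ of $\frl$ in which $\alpha$ occurs, since otherwise $s_\alpha\mu-\gamma$ would be a weight of lower degree. Equivalently:
\begin{equation}\label{star}
\text{if $\delta\neq\alpha$ is a positive root of $\frl$ and $\langle\mu,\delta^\vee\rangle>0$, then $\alpha$ does not occur in $s_\alpha\delta$.}
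\end{equation}

If $C=\{\alpha\}$ there is nothing to prove. Otherwise \eqref{star} applied to $\delta=\theta$ gives $\langle\theta,\alpha^\vee\rangle=1$. So $\alpha$ has coefficient $1$ in $\theta$ and is joined to the affine node of the extended diagram of $C$. This happens only if $C$ is a chain $\gamma_1,\dots,\gamma_r$ of type $A_r$ with $\gamma_1=\alpha$. Now \eqref{star} applied to $\delta=\gamma_2+\dots+\gamma_r$ shows that $\mu$ is a multiple of $\varpi_{\gamma_1}$. The lowest weight of $U$, which is the restriction of $\beta$, is then a multiple of $\varpi_{\gamma_r}$. So $\beta$ is joined only to $\gamma_r$.
\end{proof}

\begin{cor}\label{list}
In the setting of Proposition \ref{chain}, either $r=1$ or one of the following holds:
\begin{enumerate}
\item[\rm(H)] $\frg$ is Hermitian and $\fra=\frg_1$;
\item[\rm(C)] $\frg$ is classical and $V(\varpi_\alpha)$ is a standard representation;
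\item[\rm(S)] $\frg$ has type $D_m$ with $m\geq5$, $V(\varpi_\alpha)$ is a half-spin representation, and $r=2$;
\item[\rm(E)] $\frg$ is exceptional and $(\frg,\alpha,r)$ appears in the table
\begin{center}
\begin{tabular}{c|c|c|c|c|c|c}
$\frg$ & $F_4$ & $E_6,E_7,E_8$ & $E_6$ & $E_7,E_8$ & $E_7$ & $E_8$\\ \hline
$\alpha$ & $\alpha_1,\alpha_4$ & $\alpha_2$ & $\alpha_1,\alpha_6$ & $\alpha_1$ & $\alpha_7$ & $\alpha_8$\\ \hline
$r$ & $2$ & $2$ & $2,3$ & $2,3$ & $2,3,4$ & $2,3,4,5$
\end{tabular}
\end{center}
\end{enumerate}
Moreover, if $\frg$ is not Hermitian and $k\geq2$, then $\dim V(k\varpi_\alpha)^2>\binom{r+1}{2}$.
\end{cor}
\begin{proof}
In case ii) with $r\geq2$, the chain starts at an end of $\Delta$, contains only simple edges, and does not go past a branch node. This gives the list.

For the last claim, the $\frl$-submodule generated by $v$ is the $k$-th symmetric power of a standard representation of $\frsl_{r+1}$. Its part of degree $2$ has dimension $\binom{r+1}2$. If $\beta\notin C$ is joined to $\gamma_r$, then $-k\varpi_\alpha+\gamma_1+\dots+\gamma_r+\beta$ is a further weight of degree $2$.
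\end{proof}

\section{Quasi-Frobenius modules}

By Lemma \ref{basic} it is enough to describe the quasi-Frobenius modules whose Lie algebra is simple.

\begin{theorem}\label{quasi}
Let $M$ be a quasi-Frobenius module with $\frg$ simple, and let $r=\dim M^1$. Then $M=V(k\varpi_\alpha)$ for some $\alpha\in\Delta_1$ and $k\geq1$, and one of the cases {\rm(H), (C), (S), (E)} holds. If $r=1$, then $\frg=\frsl_2$.
\end{theorem}
\begin{proof}
Since $\frg$ is generated by $\frg_1$ and $\frg_{-1}$, we have $\Delta=\Delta_0\sqcup\Delta_1$. Let $e\in\fra$ be Lefschetz. By \eqref{open}, all the components $e_\beta$ are non-zero. Write $M=V(\lambda)$. By \eqref{deg1}, $\fra$ projects onto $\bigoplus_{\alpha\in\Sigma}\frg_1^\alpha$.

Suppose that $\Sigma$ contains two roots $\alpha\neq\alpha'$. Choose $a\in\fra$ with $a_\alpha=e_\alpha$ and $a_{\alpha'}=0$, and let $v_\alpha$ span $V(\varpi_\alpha)^0$. Then $av_\alpha=ev_\alpha$. As $a$ and $e$ commute, $a^jv_\alpha=e^jv_\alpha$ for all $j$. When $j$ is the top degree of $V(\varpi_\alpha)$, Hard Lefschetz shows that $e^jv_\alpha$ is a highest weight vector, so its weight involves $\alpha'$. But $a^jv_\alpha$ is a sum of vectors whose weights do not involve $\alpha'$. This is a contradiction, so $\lambda=k\varpi_\alpha$ and Corollary \ref{list} applies.

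If $r=1$, then $\fra v=\bbC ev$, so $\bbC[e]v$ is stable under $\fra$. It equals $M$ by Lemma \ref{basic} ii). Then every $a\in\fra$ acts as a multiple of $e$, and $\frg=\frsl_2$.
\end{proof}

\subsection{The volume form}

The next lemma will also be used in \S5, so we state it without Lefschetz elements.

\begin{lemma}\label{volume}
Let $\frg$ be a graded semisimple Lie algebra with simple factors $\frg^{(j)}$. Let $M=\bigotimes M_j$, where $M_j=V(k_j\varpi_j)$ is a $\frg^{(j)}$-module and $\varpi_j$ is the fundamental weight of a simple root of degree $1$. Assume that $M$ has top degree $n$ and carries an invariant non-degenerate form $\phi$. Let $\fra\subseteq\frg_1$ be an abelian subspace with $\fra v=M^1$.

Then $F(a)=\phi(a^nv,v)$ depends only on $av\in M^1=\bigoplus M_j^1$, and
$$F=\prod_j F_j^{k_j}$$
for forms $F_j$ of positive degree on $M_j^1$. If $F\neq0$ and $\frg^{(j)}$ is Hermitian, then $F_j$ is a power of a Jordan norm.
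\end{lemma}
\begin{proof}
If $av=bv$ then $a^nv=b^nv$. Each $V(\varpi_j)$ is self-dual, so its top piece is a line, of some degree $n_j>0$, and $n=\sum k_jn_j$. Let $v_j$ span $V(\varpi_j)^0$ and let $F_j(a)$ be the coordinate of $a^{n_j}v_j$ on the top line. Embed $M$ in $\bigotimes V(\varpi_j)^{\otimes k_j}$ by $v\mapsto\bigotimes v_j^{\otimes k_j}$. Then $a^nv$ is a fixed non-zero multiple of $\bigotimes(a^{n_j}v_j)^{\otimes k_j}$, which gives the factorization after rescaling.

If $\frg^{(j)}$ is Hermitian, then $M_j^1\cong\frg^{(j)}_1$ and $F_j$ is a semi-invariant of $\frg_0^{(j)}$. We conclude by \S\ref{jordan}.
\end{proof}

We call $F$ the \emph{volume form} of $M$.

\begin{cor}\label{kahler}
Let $X$ be a connected compact K\"ahler manifold of dimension $n\geq1$. Let $\fra$ be $H^2(X)$, or $H^{1,1}(X)$, or, for $X$ projective, the span of the divisor classes. Let $M\subseteq H(X)$ be the submodule generated by $1$ under $\frg=\frg(\fra,H(X))$.
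\begin{enumerate}[i)]
\item $M$ is a tensor product of modules as in Theorem \ref{quasi}, and $\sum\dim M_j^1=\dim\fra$.
\item If $\dim\fra\geq6$ and the form $a\mapsto\int_Xa^n$ on $\fra$ is irreducible and is not a Jordan norm, then the image of $\frg$ in $\End(M)$ is $\aut(M,\phi)$.
\end{enumerate}
\end{cor}
\begin{proof}
The algebra $\frg$ is semisimple by \cite[(1.6)]{LL}. The module $M$ is generated by a lowest weight vector, so it is irreducible. We claim that $M^1=\fra$. This is clear in the first case. In the second, $M$ consists of classes of type $(p,p)$. In the third, $M$ is spanned by rational classes of type $(p,p)$, and we use the Lefschetz theorem on $(1,1)$-classes. So $M$ is quasi-Frobenius, which gives i).

The intersection form is non-zero on $M$, so $M$ is self-dual. Under the hypotheses of ii), Lemma \ref{volume} shows that there is a single factor, that $k=1$, and that we are not in case (H). Cases (S) and (E) require $r\leq5$. So $M$ is a self-dual standard representation of a classical Lie algebra.
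\end{proof}

\section{The conjecture of Looijenga and Lunts}

\begin{theorem}\label{main}
Let $A$ be a standard Artinian Gorenstein algebra such that $A^1$ contains a Lefschetz element. Then $A=A_1\otimes\dots\otimes A_m$ as graded algebras, where the Lie algebras of the $A_j$ are the simple factors of $\frg(A^1,A)$. For each $j$, either $A_j$ is a Jordan module or its Lie algebra is $\aut(A_j,\phi)$.
\end{theorem}

We have to exclude the cases (S) and (E). The plan is to pass to small quotients of $A$, whose Hilbert functions turn out to be impossible. One grading of $E_7$ survives this test, and we treat it in the Appendix.

\subsection{Quotients defined by subdiagrams}

Let $A=V(\varpi_\alpha)$ be a Frobenius module with $\frg$ simple, and let $\Delta'\subseteq\Delta$ be a connected subdiagram containing the chain $C$. Let $\frg'$ be the corresponding simple subalgebra. Let $A'$ be the sum of the weight spaces of $A$ whose weights involve only roots of $\Delta'$. This is the irreducible $\frg'$-module of lowest weight $-\varpi_\alpha$.

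\begin{lemma}\label{quotient}
Assume that $A'$ is self-dual, and let $n'$ be its top degree. Then $A'$ is a standard Artinian Gorenstein algebra with $\dim A'^1=r$. It is an orthogonal $\frg'$-module if $n'$ is even, and a symplectic one if $n'$ is odd.
\end{lemma}
\begin{proof}
The sum $I$ of the remaining weight spaces is stable under all positive root vectors, hence under $\fra$. So $I$ is an ideal, and $A'\cong A/I$ is a standard algebra on which $a\in\fra$ acts through its projection to $\frg'_1$. An invariant form $\phi'$ on $A'$ therefore satisfies $\phi'(x,y)=(-1)^i\phi'(xy,1)$ for $y\in A'^i$. The linear form $\phi'(\,\cdot\,,1)$ is supported on the highest weight line, which has degree $n'$. Both claims follow.
\end{proof}

We use two consequences of Macaulay's bound \cite[Theorem 4.2.10]{BH} for a standard algebra $B$. If $\dim B^2\leq2$, then $\dim B^i$ is non-increasing for $i\geq2$. If $\dim B^3=5$, then $\dim B^4\leq6$.

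\begin{lemma}\label{small}
Let $B$ be a standard Artinian Gorenstein algebra of socle degree $d$, with $\dim B^1=r$.
\begin{enumerate}[i)]
\item If $r=2$, then $\dim B=st$ and $d=s+t-2$ for some integers $s,t\geq2$.
\item If $r\geq3$, $d$ is even and $r+2<\dim B\leq12$, then the Hilbert function of $B$ is $(1,3,3,3,1)$ or $(1,3,4,3,1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case i), $B$ is a complete intersection of two forms, of degrees $s$ and $t$ \cite[Corollary 21.20]{Ei}.

In case ii) we have $d\geq4$. Since $\dim B^{d-1}=r\geq3$, Macaulay's bound gives $\dim B^2\geq3$. If $d\geq6$, symmetry gives $\dim B\geq2(1+3+3)>12$. So $d=4$ and $\dim B=2+2r+\dim B^2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Lemmas \ref{basic} and \ref{gor}, $A$ is a tensor product of Frobenius modules $A_j$. This is an isomorphism of cyclic $\Sym(\fra)$-modules matching the generators, hence an isomorphism of algebras. So we may assume that $\frg$ is simple, and that it is not Hermitian.

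By Theorem \ref{quasi} we have $r\geq2$ and $A=V(k\varpi_\alpha)$. Since $\dim A^2\leq\binom{r+1}2$, Corollary \ref{list} gives $k=1$. The module $A$ is self-dual. In case (C) this means that $\frg=\aut(A,\phi)$. Self-duality also excludes $D_m$ with $m$ odd in case (S), and the pairs $(E_6,\alpha_1)$ and $(E_6,\alpha_6)$ in case (E). We go through the remaining possibilities.

\medskip\noindent\emph{The pairs $(F_4,\alpha_1)$, $(E_6,\alpha_2)$, $(E_7,\alpha_1)$, $(E_8,\alpha_8)$.}
Here $A$ is the adjoint representation. The subspace of $\frg$ killed by $\fra$ contains $\fra$, so it has dimension at least $2$. But the socle of $A$ is a line.

\medskip\noindent\emph{The pair $(F_4,\alpha_4)$.}
Here $r=2$, and $A$ is orthogonal of dimension $26$. Lemma \ref{small} i) gives $\{s,t\}=\{2,13\}$, so the socle degree is odd. This contradicts Lemma \ref{quotient} with $\Delta'=\Delta$.

\medskip\noindent\emph{Case {\rm(S)} with $m\geq6$, and the pairs $(E_7,\alpha_2)$, $(E_8,\alpha_2)$.}
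Here $r=2$, and $\alpha$ is a spin node of a subdiagram $\Delta'$ of type $D_6$. So $A'$ is symplectic of dimension $32$. But $st=32$ with $s,t\geq 2$ forces $s+t-2$ to be even.

\medskip\noindent\emph{The pair $(E_8,\alpha_1)$.}
Take $\Delta'=\{\alpha_1,\dots,\alpha_5\}$, of type $D_5$. Then $A'$ is orthogonal of dimension $10$. If $r=2$, then $\{s,t\}=\{2,5\}$ and $n'$ is odd, which is impossible. The case $r=3$ is excluded by Lemma \ref{small} ii).

\medskip\noindent\emph{The pair $(E_7,\alpha_7)$.}
Here $A$ is symplectic of dimension $56$. Put $d_i=\deg\alpha_i\in\{0,1\}$ and take $\Delta'=\{\alpha_2,\dots,\alpha_7\}$, of type $D_6$. Then $A'$ is orthogonal of dimension $12$. The top degrees of $A$ and $A'$ are
\begin{align*}
n&=2d_1+3d_2+4d_3+6d_4+5d_5+4d_6+3d_7,\\
n'&=d_2+d_3+2(d_4+d_5+d_6+d_7).
\end{align*}
Since $n'$ is even, $d_2=d_3$.

If $r=2$, then $d_7=d_5=1$ and $d_6=0$. As $n$ is odd, Lemma \ref{small} i) gives $\{s,t\}=\{7,8\}$ and $n=13$. So $2d_1+7d_2+6d_4=5$, which has no solution.

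If $r\geq3$, Lemma \ref{small} ii) gives $r=3$ and $n'=4$. Hence $d_7=d_4=1$ and $d_2=d_3=d_5=d_6=0$. There are two gradings left, and the weights of $V(\varpi_7)$ give the following Hilbert functions:
\begin{align*}
\Delta_1&=\{\alpha_1,\alpha_4,\alpha_7\}: &&(1,3,4,5,7,8,8,7,5,4,3,1),\\
\Delta_1&=\{\alpha_4,\alpha_7\}: &&(1,3,6,9,9,9,9,6,3,1).
\end{align*}
In the first, the step from $5$ to $7$ violates Macaulay's bound. The second is excluded by Proposition \ref{e7} in the Appendix. \qed

\subsection{Consequences}

\begin{cor}\label{volumecor}
Let $A$ be as in Theorem \ref{main}, with volume form $F(a)=\int a^n$. Assume that $F$ is not a power of a Jordan norm, and that in no system of coordinates is it a product of two non-constant forms in disjoint sets of variables. Then $\frg(A^1,A)=\aut(A,\phi)$.
\end{cor}
\begin{proof}
By Lemma \ref{volume} there is only one factor in Theorem \ref{main}, and it is not a Jordan module.
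\end{proof}

\begin{example}
Let $A$ be the coinvariant algebra of an irreducible finite Coxeter group of rank at least $2$. It has Lefschetz elements by \cite{EW}. Its volume form is the product of the equations of the reflecting hyperplanes. This is not a power of an irreducible polynomial, and it does not split into disjoint sets of variables because the group is irreducible. Hence $\frg=\aut(A,\phi)$. For Weyl groups we recover the computation of $\frg_{NS}(G/B)$ in \cite[\S5]{LL}.
\end{example}

\begin{example}
Case (S) of Theorem \ref{quasi} does occur. The blow-up of $\bbP^{2m}$ at a point has volume form $x^{2m}-y^{2m}$, so for $m\geq3$ its Lie algebra is $\frso_{4m}$. Both spin nodes have degree $1$, so a half-spin module $M$ has $\dim M^0=1$, and one finds $\dim M^1=2$. If $\fra v$ were a line, the last paragraph of the proof of Theorem \ref{quasi} would give $\frg=\frsl_2$. So $M$ is quasi-Frobenius. By Theorem \ref{main} it is not Frobenius.
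\end{example}

\section{Application to Calabi--Yau monodromy}

Let $S$ be a smooth connected quasi-projective variety. Consider a polarized integral variation of Hodge structure of weight $n$ on $S$, with fibre $H=\bigoplus_{p,q\geq0} H^{p,q}$ at a point $s$. We assume that $\dim H^{n,0}=1$ and that the Kodaira--Spencer map
$$T_sS\to\Hom(H^{n,0},H^{n-1,1})$$
is surjective. This holds for the middle primitive cohomology of a polarized family of $n$-dimensional manifolds with trivial canonical bundle, provided that the family is complete at $s$.

Let $G$ be the identity component of the Zariski closure of the monodromy group, and $\frg$ its Lie algebra. We recall two standard facts. The group $G$ is semisimple \cite[(4.2.9)]{De}. The algebra $\frg$ is a Hodge substructure of $\End(H)$, and the period map of the universal cover $\widetilde S$ takes values in a single $G$-orbit of flags, see \cite{An} and \cite[Chapter III]{GGK}.

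We put $H^{n-i,i}$ in degree $i$. This grades $\frg$, and the orbit is $G/P$, where $P$ has Lie algebra $\frg_{\leq0}$. By Griffiths transversality and flatness, the image of the derivative of the period map at $s$ is an abelian subspace $\fra\subseteq\frg_1$.

Let $v$ span $H^{n,0}$. It is a lowest weight vector, so it generates an irreducible $\frg$-submodule $M\subseteq H$, and $M^1=\fra v=H^{n-1,1}$. Write $M=\bigotimes M_j$, where $j$ runs over the simple factors of $\frg$ that act non-trivially on $M$, and put $r_j=\dim M_j^1$. Then $\sum r_j=h^{n-1,1}$. If $Q$ denotes the polarization, the form $Q(a^nv,v)$ on $M^1$ is the Yukawa coupling.

\begin{theorem}\label{monodromy}
\begin{enumerate}[i)]
\item Each $M_j$ has the form $V(k\varpi_\alpha)$, and either $r_j=1$ or one of {\rm(H), (C), (S), (E)} holds. In particular, a factor with $r_j\geq6$ is Hermitian, or is classical and acts by a Cartan power of a standard representation.
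\item Assume that $h^{n-1,1}\geq6$ and that the Yukawa coupling is irreducible and is not a Jordan norm. Then $G$ acts on $M$ as the full group $\mathrm{Sp}(M)$ or $\mathrm{SO}(M)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The gradings at different points are conjugate under $G$, so in i) we may take $s$ to be general. Fix a simple factor and, to lighten the notation, denote it again by $G$. Let $p:\widetilde S\to G/P$ be the corresponding component of the period map. Its image is stable under a Zariski dense subgroup of $G$, so it is Zariski dense.

For a simple root $\beta\notin\Delta_0$, let $P_\beta\supseteq P$ be the maximal parabolic subgroup omitting $\beta$, and let $p_\beta:\widetilde S\to G/P_\beta$ be the induced map. It is not constant. Its derivative is zero if $\deg\beta\geq2$, and is $a\mapsto a_\beta$ if $\deg\beta=1$. Hence $\Delta=\Delta_0\sqcup\Delta_1$, and at a general point $\fra$ has a non-zero projection to every $\frg_1^\beta$.

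Write $M_j=V(\lambda)$ and suppose that the support of $\lambda$ contains two roots $\alpha\neq\alpha'$. By \eqref{deg1}, near $s$ the derivative of $(p_\alpha,p_{\alpha'})$ has image $\frg_1^\alpha\oplus\frg_1^{\alpha'}$. So the local fibre $T$ of $p_{\alpha'}$ through $s$ is a manifold on which $p_\alpha$ has the same constant rank as on $\widetilde S$. Thus $p_\alpha(T)$ contains the image under $p_\alpha$ of a neighbourhood of $s$.

Now embed $G/P_\alpha$ in $\bbP(V(\varpi_\alpha))$. Since $p(T)\subseteq P_{\alpha'}/P$, the set $p_\alpha(T)$ lies in the span of the weight spaces not involving $\alpha'$. This is a proper linear subspace. By analytic continuation it contains the whole image of $p_\alpha$, which contradicts density. So $\lambda=k\varpi_\alpha$, and i) follows from Corollary \ref{list}.

In ii) the Yukawa coupling is non-zero. So $M$ has top degree $n$ and $Q$ is non-degenerate on it. We conclude by Lemma \ref{volume}, as in the proof of Corollary \ref{kahler}.
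\end{proof}

\section{A projective manifold with an exceptional factor}

Theorem \ref{quasi} shows that $G_2$ cannot act on the submodule generated by $1$. It can act elsewhere in the cohomology.

Let $W\subset\bbP^7$ be the smooth fivefold $\sum x_i^2=\sum c_ix_i^2=0$, where $c_0,\dots,c_7$ are distinct. Let $\iota$ be the involution that changes the sign of $x_4,\dots,x_7$. Its fixed locus consists of two elliptic curves $Z$ and $Z'$, each with normal bundle $\mathcal O(1)^{\oplus4}$. The quotient $X_1$ by $\iota$ of the blow-up of $W$ along $Z\cup Z'$ is smooth and projective. Over $Z$ it contains a divisor $D\cong Z\times\bbP^3$, whose normal bundle has degree $-2$ on lines of $\bbP^3$. Fix a line $\Gamma\subset\bbP^3$ and let $X$ be the blow-up of $X_1$ along $Z\times\Gamma$.

\begin{theorem}\label{g2}
The Lie algebra $\frg_{NS}(X)$ has a simple factor of type $G_2$.
\end{theorem}
\begin{proof}
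Let $u\in H^2(X)$ be the pull-back of the class of $D$, and let $w$ be the class of the last exceptional divisor. Then $H^2(X)$ is spanned by $u$, $w$, the class $u'$ of the divisor over $Z'$, and an ample class $\eta$ pulled back from $W/\iota$. Since $H^1(W)=H^3(W)=0$, the blow-up formula gives $H^1(X)=0$ and
$$H^3(X)=H^1(Z)u\oplus H^1(Z)w\oplus H^1(Z')u' .$$

The classes $u$ and $w$ are supported on the preimage of $Z$. So for $\xi\in H^1(Z)$, and for a polynomial $p(u,w)$ without constant term, there is a class $\xi p\in H(X)$ with the same support. It is killed by $u'$, and also by $\eta$ because $H^3(Z)=0$. If $pp'$ has degree $4$, then $\int_X(\xi p)(\xi'p')$ is the product of $\int_Z\xi\xi'$ and the intersection number of $pp'$ on a fibre over $Z$. On such a fibre the normal bundle of $\Gamma$ has degree $1+1-2=0$, and the intersection numbers are
$$u^4=-8,\qquad u^3w=u^2w^2=0,\qquad uw^3=-2,\qquad w^4=0 .$$

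Fix $\xi\neq0$ and let $N$ be the span of the classes $\xi p$. We omit $\xi$ from the notation. By Poincar\'e duality and the description of $H^1(X)$ and $H^3(X)$, the space $N$ has the basis
$$u,\ w\in H^3(X),\qquad u^2,\ uw,\ w^2\in H^5(X),\qquad u^3,\ uw^2\in H^7(X).$$
The relations are $u^2w=0$ and $w^3=\frac14u^3$, together with the vanishing of all monomials of degree at least $4$.

By Lemma \ref{basic} ii), $N$ is a $\frg_{NS}(X)$-submodule. Let $\overline\frg$ be the image of $\frg_{NS}(X)$ in $\End(N)$. We claim that $N$ is irreducible. Otherwise $N=N'\oplus N''$ with both summands non-zero. As $N$ is generated by its lowest piece, $N'$ and $N''$ contain non-zero linear forms $a'$ and $a''$ in $u,w$. Then $a'a''\in N'\cap N''=0$, contradicting the independence of $u^2,uw,w^2$.

Consider the following element of degree zero in $\bigwedge^3N$:
$$\varphi=\tfrac14\,u\wedge u^2\wedge u^3-w\wedge w^2\wedge u^3-2\,u\wedge uw\wedge uw^2-w\wedge u^2\wedge uw^2+u^2\wedge uw\wedge w^2 .$$
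The relations show directly that multiplication by $u$ and by $w$, acting as derivations, both kill $\varphi$. So $\overline\frg$ kills $\varphi$, by Lemma \ref{basic} i).

The irreducible semisimple subalgebras of $\frsl_7$ are $\frsl_2$, $G_2$, $\frso_7$ and $\frsl_7$. The last two have no invariants in $\bigwedge^3\bbC^7$. The first does not contain two independent commuting elements such as $u$ and $w$. Hence $\overline\frg$ has type $G_2$. Being a quotient of the semisimple algebra $\frg_{NS}(X)$, it is one of its factors.
\end{proof}

\appendix

\section{Appendix: The remaining grading of $E_7$}

\begin{prop}\label{e7}
There is no Frobenius module $A=V(\varpi_7)$ with $\frg=E_7$ and $\Delta_1=\{\alpha_4,\alpha_7\}$.
\end{prop}

Assume that there is one. The semisimple part of $\frg_0$ is $\frsl_3\times\frsl_2\times\frsl_3$, with diagrams $\{\alpha_5,\alpha_6\}$, $\{\alpha_2\}$ and $\{\alpha_1,\alpha_3\}$. We use the following facts, which are read off from the weights:
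\begin{itemize}
\item $A^1$ is a standard representation of the first factor;
\item $A^2=\bbC^2\otimes\bbC^3$ is a product of standard representations of the other two factors;
\item $A^3$ is irreducible of dimension $9$;
\item the top piece of $\frg$ is $\frg_5$, and it has dimension $3$.
\end{itemize}
We first extract from $\frg_5$ a linear map on $A^4$ with two equivariance properties, and then show that they are incompatible.

\subsection{A linear map on $A^4$}

An element $z\in\frg_5$ commutes with $\fra$, so it acts as multiplication by $z\cdot1\in A^5$. Define $b:A^4\to\frg_5^*$ by $b(c)(z)=\phi(z\cdot1,c)$. This map is non-zero. For $x\in A^i$ and $y\in A^{4-i}$ we have $b(xy)(z)=(-1)^i\phi(zx,y)$. Hence each bilinear map $(x,y)\mapsto b(xy)$ is $\frg_0$-equivariant.

Take $i=2$. The module $\Sym^2(\bbC^2\otimes\bbC^3)$ has two irreducible summands, of dimensions $18$ and $3$. So we can identify $\frg_5^*$ with $\bigwedge^2\bbC^3$ in such a way that
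\begin{equation}\label{segre}
b\big((u\otimes v)\cdot(u'\otimes v')\big)=\omega(u,u')\,v\wedge v',
\end{equation}
where $\omega$ is a symplectic form on $\bbC^2$.

Take $i=3$. We obtain a non-zero equivariant map $A^3\to\Hom(A^1,\bigwedge^2\bbC^3)$. It is injective since $A^3$ is irreducible, and both sides have dimension $9$. Therefore
\begin{equation}\label{onto}
c\longmapsto\big(a\mapsto b(ac)\big)\quad\text{maps $A^3$ onto }\Hom\big(A^1,{\textstyle\bigwedge^2}\bbC^3\big).
\end{equation}

\subsection{Proof of Proposition \ref{e7}}

Let $e\in A^1$ be Lefschetz. The map $\frg_1\to A^1\oplus\Hom(A^1,A^2)$ is surjective, because its two components are non-zero and their targets are non-isomorphic irreducible $\frg_0$-modules. By \eqref{open}, the pair $(e,e|_{A^1})$ therefore has a dense orbit under the group generated by $\frg_0$. This group preserves the Segre variety $\bbP^1\times\bbP^2\subset\bbP(A^2)$, and a general plane meets the Segre variety in three points in general position. So there is a basis $a_1,a_2,a_3$ of $A^1$ with
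$$e=a_1+a_2+a_3,\qquad ea_i=u_i\otimes v_i ,$$
where the $u_i\in\bbC^2$ are pairwise independent and the $v_i$ form a basis of $\bbC^3$. For $y=\sum_m y_m\otimes v_m\in A^2$, formula \eqref{segre} gives
\begin{equation}\label{wedge}
b(ea_iy)=\sum_m\omega(u_i,y_m)\,v_i\wedge v_m\;\in\;v_i\wedge\bbC^3 .
\end{equation}
The three subspaces $v_i\wedge\bbC^3$ have zero intersection, so $b(ea_1a_2a_3)=0$.

Now let $y=a_1a_2$. Taking $i=3$ in \eqref{wedge}, we see that $y_1$ and $y_2$ are multiples of $u_3$. The element $b(ea_1y)=b(ea_2\cdot a_1^2)$ lies in $v_2\wedge\bbC^3$, so $\omega(u_1,y_3)=0$. In the same way $\omega(u_2,y_3)=0$, and thus $y_3=0$. By symmetry, for $\{i,j,k\}=\{1,2,3\}$ there are vectors $w_k\in\bbC^3$ with
$$a_ia_j=u_k\otimes w_k .$$
It follows from \eqref{segre} that
$$b(a_i^2a_j^2)=0,\qquad n_i:=b(a_i^2a_ja_k)=\omega(u_j,u_k)\,w_j\wedge w_k .$$

We have $n_1+n_2+n_3=b(ea_1a_2a_3)=0$. Wedging with $w_1$ gives $w_1\wedge w_2\wedge w_3=0$. So the $w_i$ lie in a plane, and all the $n_i$ are multiples of a single bivector $\nu$. Choose scalars $s_1,s_2,s_3$, not all zero, such that $s_iv_i\wedge\nu$ does not depend on $i$. Define a linear form on $A^3$ by
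$$\delta(c)=\sum_is_i\,v_i\wedge b(a_ic)\;\in\;{\textstyle\bigwedge^3}\bbC^3 .$$
By \eqref{onto}, $\delta\neq0$.

On the other hand, \eqref{wedge} shows that $\delta$ vanishes on $eA^2$. Moreover $b(a_1^3a_2)=b(ea_1^2a_2)-n_1$, and $v_1\wedge b(ea_1^2a_2)=0$. Hence
$$\delta(a_1^2a_2)=(s_3v_3-s_1v_1)\wedge n_1=0 .$$
Likewise $\delta(a_i^2a_j)=0$ for all $i\neq j$. These monomials, together with $eA^2$, span $A^3$. So $\delta=0$, a contradiction. \qed

\end{document}
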